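\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\rank}{rank}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Commuting matrices over arbitrary sets]{A sharp estimate for commuting matrices with entries from an arbitrary set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the number of commuting pairs of $n\times n$ matrices whose entries lie in a finite set $A\subset\R$. For every sufficiently large $n$ we show that this number is
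$$
O_n\bigl(|A|^{n^2+1}\bigr),
$$
which is best possible. When $A$ is an interval of integers, this proves a conjecture of Browning, Sawin and Wang for all large $n$, and we also obtain an asymptotic formula. The proof uses invariance under conjugation to pass to an incidence problem between some of the rows and some of the columns of the two matrices. We treat that problem by comparing solutions which are close together in the ordering of $A$.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$ be an integer and $A\subset\R$ a finite nonempty set. We write $M_n(A)$ for the set of $n\times n$ matrices with entries in $A$ and define
$$
C_n(A)=|\{(X,Y)\in M_n(A)^2 : XY=YX\}|.
$$
By a theorem of Motzkin and Taussky~\cite{MT} and Gerstenhaber~\cite{Ger}, the commuting pairs of complex matrices form an irreducible variety of dimension $n^2+n$, and hence
\begin{equation}
\label{eq:trivial}
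C_n(A)\ll |A|^{n^2+n}.
\end{equation}
The formula of Feit and Fine~\cite{FF} shows that this exponent is attained if $A$ is replaced by a finite field. In the other direction, if $0\in A$ then the pairs in which $Y$ is a scalar matrix give
\begin{equation}
\label{eq:lower}
C_n(A)\ge |A|^{n^2+1}.
\end{equation}

The case which has received most attention is
$$
A_T=\{a\in\Z : |a|\le T\}.
$$
Using exponential sums over finite fields, Browning, Sawin and Wang~\cite{BSW} proved that
\begin{equation}
\label{eq:BSW}
C_n(A_T)\ll T^{n^2+2-2/(n+1)},
\end{equation}
and conjectured that the correct exponent is $n^2+1$. Chapman and Mudgal~\cite{CM} have confirmed this exponent for $n=2$ and $n=3$, with an asymptotic formula when $n=2$. For general $n$ we are not aware of any improvement on~\eqref{eq:BSW}.

For an arbitrary set of real numbers, reduction modulo primes is not available and the problem becomes one of sum-product type. Indeed, arithmetic progressions give many pairs of the form $(X,X+\mu\,\Id)$ and geometric progressions give many pairs of the form $(X,\lambda X)$. Mudgal~\cite{Mud} studied the case $n=2$ from this point of view and improved on~\eqref{eq:trivial} by means of incidence geometry. See also~\cite{MOS,ShSh} for other problems on counting matrices with restricted entries.

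Here we show that, for large $n$, the exponent in~\eqref{eq:lower} is the largest that any set $A\subset\R$ can achieve. We single out a fixed proportion of the rows of $X$ and $Y$, together with the corresponding columns. These satisfy a system of bilinear equations. We prove that on any invariant family of solutions, subject to a rank condition, the number of points with coordinates in $A$ is much smaller than the dimension of the family allows. This saving is large enough that all the other entries can be handled by counting dimensions. The idea of dividing a Cartesian product into cells and comparing points in a common cell is well known in incidence geometry; see Solymosi and Tardos~\cite{SoTar} and Solymosi and Zahl~\cite{SoZ}. Our contribution is to combine it with invariance under conjugation, which guarantees that each comparison imposes many new linear conditions.

\subsection*{Asymptotic notation}
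The expressions $F\ll G$, $G\gg F$ and $F=O(G)$ all mean that $|F|\le CG$, where $C$ may depend on $n$ but not on $A$ or $T$.

\section{Main results}

We begin with an upper bound matching~\eqref{eq:lower}.

\begin{theorem}
\label{thm:one}
Let $n\ge10^7$. For every finite set $A\subset\R$ we have
$$
C_n(A)\ll |A|^{n^2+1}.
$$
\end{theorem}

We have not tried to optimise the constant $10^7$. However, our method does require $n$ to be large, and we do not settle the problem for small $n$.

The next result shows that few commuting pairs are far from satisfying a linear relation with the identity. Define
$$
t(X,Y)=\min\{\rank(\alpha X+\beta Y+\gamma\,\Id) : \alpha,\beta,\gamma\in\C,\ (\alpha,\beta)\ne(0,0)\},
$$
so that $t(X,Y)=0$ exactly when $\Id,X,Y$ are linearly dependent.

\begin{theorem}
\label{thm:two}
Let $n\ge10^7$ and $1\le t\le n$, and put $c=10^{-7}$. For every finite set $A\subset\R$, the number of commuting pairs $(X,Y)\in M_n(A)^2$ with $t(X,Y)\ge t$ is
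$$
O\bigl(|A|^{n^2-ctn}\bigr).
$$
\end{theorem}

For $t<n/2$ only the value of $c$ can be improved. To see this, take block diagonal matrices $X=X_1\oplus X_2$ and $Y=X_1\oplus(-X_2)$, where $X_1\in M_t(A_T)$ is nonsingular and $X_2\in M_{n-t}(A_T)$ has distinct eigenvalues. This gives $\gg T^{n^2-2t(n-t)}$ commuting pairs with $t(X,Y)=t$.

For intervals we obtain the conjecture of Browning, Sawin and Wang in an asymptotic form.

\begin{theorem}
\label{thm:three}
Let $n\ge10^7$. For every integer $T\ge1$ we have
$$
C_n(A_T)=\frac{2(n+3)}{n+1}\,\frac{\zeta(n^2-2)}{\zeta(n^2-1)}\,(2T)^{n^2+1}+O\bigl(T^{n^2}\bigr).
$$
\end{theorem}

\section{Preliminaries}

A subset of $\C^s$ is \emph{constructible} if it is a finite Boolean combination of zero sets of polynomials. Throughout, we also require that $s$, the number of polynomials and their degrees are $O(1)$. Dimension means complex dimension, with $\dim\emptyset=-\infty$. For $Z\subseteq\C^s$ we write
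$$
Z(A)=Z\cap A^s.
$$

Let $Z\subseteq\C^s\times\C^{s'}$ be constructible, with fibres $Z_u$ for $u\in\C^s$. It is standard that the fibres of $Z$, its projections, the $O(1)$ irreducible components of its closure and the sets $\{u:\dim Z_u=j\}$ are constructible in the same sense, and that
\begin{equation}
\label{eq:fibres}
\dim Z=\max_{j\ge0}\bigl(j+\dim\{u:\dim Z_u=j\}\bigr).
\end{equation}
See~\cite[Chapters~3 and~6]{Mar}, and~\cite{BGT} for the uniformity of such statements.

Given an integer $1\le M\le|A|$, we split $A$ into $\lceil|A|/M\rceil$ \emph{blocks}, each consisting of at most $M$ consecutive elements. A \emph{cell} of $A^s$ is a Cartesian product of $s$ blocks. Our first lemma is a special case of known bounds, see for example~\cite[Theorem~A.2]{SoTao}. We include the short proof.

\begin{lemma}
\label{lem:cells}
If $Z\subseteq\C^s$ is constructible, then the number of cells meeting $Z$ is $O\bigl((|A|/M)^{\dim Z}\bigr)$.
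\end{lemma}

\begin{proof}
Let $r=\lceil|A|/M\rceil$ and choose real numbers $c_1<\dots<c_{r-1}$ which strictly separate the blocks. The hyperplanes $x_i=c_j$ cut $\R^s$ into closed boxes, each containing exactly one cell. We show by induction on $f$ that the real points of a variety $Z$ of dimension at most $f$ meet $O(r^f)$ boxes. We may suppose that $Z$ is irreducible, and the case $f=0$ is clear.

Let $\cH$ consist of those hyperplanes $x_i=c_j$ which do not contain $Z$. By~\cite{Mil}, the set $Z\cap\R^s$ has $O(1)$ connected components, and these are path connected. On a component which meets no member of $\cH$ the sign of each $x_i-c_j$ is constant, so such a component meets at most $2^s$ boxes.

Suppose that a box contains a point of any other component. Follow a path in that component from this point until it first meets some $H\in\cH$. The path stays in the box, so the box meets $Z\cap H$. Since $\dim(Z\cap H)\le f-1$ and $|\cH|\le sr$, the induction hypothesis gives the result.
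\end{proof}

Taking $M=1$, and then using~\eqref{eq:fibres}, we deduce two estimates which will be applied repeatedly.

\begin{cor}
\label{cor:count}
If $Z\subseteq\C^s\times\C^{s'}$ is constructible, then
$$
|Z(A)|\ll|A|^{\dim Z}\qquad\text{and}\qquad\sum_{u\in A^s}|A|^{\dim Z_u}\ll|A|^{\dim Z}.
$$
\end{cor}

We use the Szemer\'edi--Trotter theorem~\cite{ST} in the following form.

\begin{lemma}
\label{lem:ST}
For $2\le s\le|A|$, the number of lines containing at least $s$ points of $A\times A$ is $O(|A|^4/s^3)$.
\end{lemma}

For a complex $n\times n$ matrix $W$ we put
$$
\tau(W)=\min_{\gamma\in\C}\rank(W-\gamma\,\Id).
$$
The next lemma is a classical dimension count.

\begin{lemma}
\label{lem:dim}
The centraliser of $W$ has dimension at most $n(n-\tau(W))$. The set $\cZ_t$ of commuting pairs of complex matrices with $t(X,Y)\le t$ satisfies
$$
\dim\cZ_t\le n^2+t+2.
$$
\end{lemma}

\begin{proof}
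The largest eigenspace of $W$ has dimension $n-\tau(W)$, so $\C^n$ is generated as a $\C[W]$-module by $n-\tau(W)$ vectors. A matrix commuting with $W$ is determined by its values on these vectors, which gives the first claim.

If $\tau(W)\le t$ then $W$ has at most $t+1$ distinct eigenvalues. Hence the possible conjugacy classes form finitely many families, one for each Jordan type, with at most $t+1$ parameters. The dimensions of a conjugacy class and of the corresponding centraliser add up to $n^2$. Thus the commuting pairs $(W,W')$ with $\tau(W)\le t$ form a set of dimension at most $n^2+t+1$. For $(X,Y)\in\cZ_t$, either $(X,Y)$ is such a pair or $(Y+\lambda X,X)$ is such a pair for some $\lambda\in\C$, and the second claim follows.
\end{proof}

For $R,C\subseteq\{1,\dots,n\}$, let $W_{RC}$ be the submatrix of $W$ with rows $R$ and columns $C$. We define the \emph{off-diagonal rank}
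$$
\sigma(W)=\max\{\rank W_{RC} : R\cap C=\emptyset\}.
$$
This quantity also appears in work on quadratic forms, see Zhao~\cite{Zhao}.

\begin{lemma}
\label{lem:sigma}
The set of matrices $W$ with $\sigma(W)\le s$ has dimension at most $(4s+1)n$.
\end{lemma}

\begin{proof}
Choose disjoint sets $R,C$ of size $\sigma(W)$ with $W_{RC}$ nonsingular. If $i,j\notin R\cup C$ are distinct, then the submatrix with rows $R\cup\{i\}$ and columns $C\cup\{j\}$ is singular. This expresses $w_{ij}$ as a rational function of entries in the rows $R$ and the columns $C$. So for each of the $O(1)$ choices of $R$ and $C$, the matrix $W$ is a rational function of its diagonal and of the at most $4sn$ entries which have an index in $R\cup C$.
\end{proof}

Let $I\subseteq\{1,\dots,n\}$ have size $k$ and let $J$ be its complement. We say that $(X,Y)$ is \emph{$(I,\rho)$-good} if the $2k$ rows of $X_{IJ}$ and $Y_{IJ}$ span a space of dimension at least $k/2$, and
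$$
\rank(\alpha X_{JI}+\beta Y_{JI})\ge\rho\quad\text{for all }(\alpha,\beta)\in\C^2\setminus\{(0,0)\}.
$$

\begin{lemma}
\label{lem:good}
Let $\rho,k$ be positive integers with $28\rho\le k\le n/2$. Suppose that $\max\{\sigma(X),\sigma(Y)\}\ge k$ and that $\sigma(\alpha X+\beta Y)\ge\rho$ for all $(\alpha,\beta)\ne(0,0)$. Then $(X,Y)$ is $(I,\rho)$-good for some $I$ of size $k$.
\end{lemma}

\begin{proof}
We may suppose that $\sigma(X)\ge k$. Choose disjoint sets $R_1,C_1$ of size $6\rho$ with $X_{R_1C_1}$ nonsingular. We have
\begin{equation}
\label{eq:3rho}
\rank(\alpha X+\beta Y)_{R_1C_1}\ge3\rho
\end{equation}
for all ratios $(\alpha:\beta)$ with at most one exception, since two exceptions would give $\rank X_{R_1C_1}<6\rho$. Let $W=\alpha X+\beta Y$ correspond to the exception, or let $W=X$ if there is none. Choose disjoint sets $R_2,C_2$ of size $\rho$ with $W_{R_2C_2}$ nonsingular, and put
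$$
S=R_2\cup C_2,\qquad R=(R_1\setminus S)\cup R_2,\qquad C=(C_1\setminus S)\cup C_2.
$$
The sets $R$ and $C$ are disjoint and have size at most $7\rho$. Removing the indices in $S$ lowers the rank in~\eqref{eq:3rho} by at most $2\rho$, so
$$
\rank(\alpha X+\beta Y)_{RC}\ge\rho\quad\text{for all }(\alpha,\beta)\ne(0,0).
$$

Since $\sigma(X)-14\rho\ge k/2$, we can also find disjoint sets $R_3,C_3$ of size $\lceil k/2\rceil$, both avoiding $R\cup C$, with $X_{R_3C_3}$ nonsingular. The sets $C\cup R_3$ and $R\cup C_3$ are disjoint and have size at most $k$. Any set $I$ of size $k$ which contains the first and avoids the second has the required property.
\end{proof}

We now come to the incidence problem. Let $k+m=n$ and consider
$$
U=(U_1,U_2)\in(\C^{k\times m})^2,\qquad V=(V_1,V_2)\in(\C^{m\times k})^2.
$$
By the rows of $U$ we mean the $2k$ rows of $U_1$ and $U_2$. We call a constructible set $\Pi$ of pairs $(U,V)$ \emph{$\rho$-admissible} if the following conditions hold.
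\begin{itemize}
\item[(a)] For every $g\in\GL_m(\C)$, the set $\Pi$ is invariant under
$$
(U_1,U_2,V_1,V_2)\mapsto(U_1g^{-1},U_2g^{-1},gV_1,gV_2).
$$
\item[(b)] The matrix $U_1V_2-U_2V_1$ is constant on $\Pi$.
\item[(c)] For $(U,V)\in\Pi$, the rows of $U$ span a space of dimension at least $k/2$.
\item[(d)] For $(U,V)\in\Pi$ and $(\alpha,\beta)\ne(0,0)$, we have $\rank(\alpha V_1+\beta V_2)\ge\rho$.
\end{itemize}
We denote the two families of fibres by
$$
\Pi_U=\{V:(U,V)\in\Pi\},\qquad\Pi^V=\{U:(U,V)\in\Pi\}.
$$

Given $U$ and row vectors $p_1,q_1,\dots,p_k,q_k\in\C^m$, let $E_0$ be the span of the rows of $U$ and let
$$
E_j=E_{j-1}+\C p_j+\C q_j,\qquad1\le j\le k.
$$
We call $(p_j,q_j)_{j=1}^k$ a \emph{chain over $U$} if, for each $j$, at least one of $p_j,q_j$ lies outside $E_{j-1}$.

\begin{lemma}
\label{lem:chain}
Let $\Pi$ be $\rho$-admissible, let $(p_j,q_j)_{j=1}^k$ be a chain over $U$, and put
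$$
L=\{V : p_jV_2=q_jV_1\ \text{for }1\le j\le k\}.
$$
Then
$$
\dim(\Pi_U\cap L)\le\dim\Pi_U-\rho k.
$$
\end{lemma}

\begin{proof}
Let $H_j$ be the space of $m\times m$ matrices $h$ with $E_jh=0$. The invertible matrices $\Id+h$ with $h\in H_0$ form a group $G$ of dimension $\dim H_0$. By~(a), this group preserves $\Pi_U$. Consider
$$
\Omega=\{(g,V)\in G\times\Pi_U : gV\in L\}.
$$
The map $(g,V)\mapsto(g,gV)$ identifies $\Omega$ with $G\times(\Pi_U\cap L)$, so
\begin{equation}
\label{eq:Omega}
\dim\Omega=\dim G+\dim(\Pi_U\cap L).
\end{equation}

Now fix $V\in\Pi_U$. The condition $(\Id+h)V\in L$ is a system of affine linear equations in $h\in H_0$, with linear part $\phi=(\phi_1,\dots,\phi_k)$ given by
$$
\phi_j(h)=p_jhV_2-q_jhV_1.
$$
By the definition of a chain, for each $j$ there is a column vector $z$ with $E_{j-1}z=0$ and $(p_jz,q_jz)\ne(0,0)$. For any row vector $w$ we have $zw\in H_{j-1}$ and
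$$
\phi_j(zw)=w\bigl((p_jz)V_2-(q_jz)V_1\bigr).
$$
By~(d), the restriction of $\phi_j$ to $H_{j-1}$ therefore has rank at least $\rho$. Since $\phi_1,\dots,\phi_{j-1}$ vanish on $H_{j-1}$, it follows that $\rank\phi\ge\rho k$. Thus
$$
\dim\Omega\le\dim\Pi_U+\dim G-\rho k,
$$
and we conclude by comparing with~\eqref{eq:Omega}.
\end{proof}

The following estimate is the main step in our argument.

\begin{lemma}
\label{lem:main}
Suppose that $1\le\rho\le k$ and $m\ge36k$. If $\Pi$ is $\rho$-admissible, then
$$
|\Pi(A)|\ll|A|^{\dim\Pi-\rho k/16}.
$$
\end{lemma}

\begin{proof}
We first bound the dimension of the fibres $\Pi^V$ from below. Let $(U,V)\in\Pi$. By~(a), the set $\Pi^V$ contains $U(\Id+h)$ whenever $hV_1=hV_2=0$ and $\Id+h$ is invertible. The first of these conditions says that each row of $h$ lies in a fixed space of dimension at least $m-2k$, and the second is a nonempty open condition. Hence~(c) gives
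\begin{equation}
\label{eq:bigfibre}
\dim\Pi^V\ge\frac{k(m-2k)}2\ge8k^2+\frac{km}4.
\end{equation}

Put
$$
M=\bigl\lceil|A|^{\rho/(4m)}\bigr\rceil
$$
and divide the set $A^{2km}$ of possible $U$ into cells. We call $(U,V)\in\Pi(A)$ \emph{rich} if the cell containing $U$ has more than $M^{8k^2}$ points of $\Pi^V$, and \emph{poor} otherwise.

By Lemma~\ref{lem:cells} and~\eqref{eq:bigfibre}, the number of poor pairs with a given $V$ is
$$
\ll\left(\frac{|A|}M\right)^{\dim\Pi^V}M^{8k^2}\le|A|^{\dim\Pi^V}M^{-km/4}\le|A|^{\dim\Pi^V-\rho k/16}.
$$
Summing over $V$ with Corollary~\ref{cor:count}, we see that the poor pairs satisfy the required bound.

Suppose next that $(U,V)$ is rich. We construct a chain over $U$. Assume that the first $j-1$ terms have been chosen, where $j\le k$, so that $\dim E_{j-1}\le4k$. A vector in $E_{j-1}$ is determined by a suitable set of at most $4k$ of its coordinates. So the cell of $U$ contains at most $M^{8k^2}$ points all of whose $2k$ rows lie in $E_{j-1}$. Hence this cell contains some $U'\in\Pi^V$ with a row outside $E_{j-1}$, say the $i$th row of $U_1'$ or of $U_2'$. Let $p_j$ and $q_j$ be the $i$th rows of $U_1'-U_1$ and $U_2'-U_2$. The rows of $U$ lie in $E_{j-1}$, so one of $p_j,q_j$ does not. Moreover, applying~(b) to $(U,V)$ and $(U',V)$ gives
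\begin{equation}
\label{eq:linear}
p_jV_2=q_jV_1.
\end{equation}

Given $U$, the pair $(p_j,q_j)$ is determined by $i$ and by $2m$ entries of $U'$, each of which lies in a known block. So as $V$ varies, the number of chains which can arise from a given $U$ is at most
$$
(kM^{2m})^k\ll|A|^{\rho k/2}.
$$
For each such chain, Lemma~\ref{lem:chain} and Corollary~\ref{cor:count} show that $O(|A|^{\dim\Pi_U-\rho k})$ points $V\in\Pi_U(A)$ satisfy~\eqref{eq:linear} for all $j$. Therefore the number of rich pairs is
$$
\ll\sum_{U\in A^{2km}}|A|^{\dim\Pi_U-\rho k/2}\ll|A|^{\dim\Pi-\rho k/2},
$$
and the lemma follows.
\end{proof}

\begin{cor}
\label{cor:main}
Let $\cZ$ be a constructible set of commuting pairs which is invariant under simultaneous conjugation. Suppose that $|I|=k$ and $1\le\rho\le k\le n/37$. Then the number of $(I,\rho)$-good pairs in $\cZ(A)$ is
$$
O\bigl(|A|^{\dim\cZ-\rho k/16}\bigr).
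$$
\end{cor}

\begin{proof}
We may take $I=\{1,\dots,k\}$. Put $m=n-k$ and write
$$
X=\begin{pmatrix}X_0&U_1\\V_1&X'\end{pmatrix},\qquad
Y=\begin{pmatrix}Y_0&U_2\\V_2&Y'\end{pmatrix}.
$$
Fix $X_0,Y_0\in M_k(A)$, and let $\cY$ be the constructible set of $(U,V,X',Y')$ for which $(X,Y)$ lies in $\cZ$ and is $(I,\rho)$-good. For $0\le j\le2m^2$, let $\Pi(j)$ be the set of $(U,V)$ over which the fibre of $\cY$ has dimension $j$. By~\eqref{eq:fibres},
$$
\dim\Pi(j)\le\dim\cY-j.
$$

Each $\Pi(j)$ is $\rho$-admissible. Indeed, for $g\in\GL_m(\C)$, conjugation by $\Id\oplus g$ preserves $\cY$ and maps fibres isomorphically onto fibres, which gives~(a). The top left block of the equation $XY=YX$ is
$$
U_1V_2-U_2V_1=Y_0X_0-X_0Y_0,
$$
which gives~(b). Conditions~(c) and~(d) restate that $(X,Y)$ is $(I,\rho)$-good.

Applying Lemma~\ref{lem:main} to $\Pi(j)$ and Corollary~\ref{cor:count} to the fibres, we get
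$$
|\cY(A)|\ll\sum_j|A|^{\dim\Pi(j)-\rho k/16}|A|^j\ll|A|^{\dim\cY-\rho k/16}.
$$
Since $\cY$ is contained in the fibre of $\cZ$ over $(X_0,Y_0)$, summing over $X_0$ and $Y_0$ with Corollary~\ref{cor:count} gives the result.
\end{proof}

\section{Proof of Theorem~\ref{thm:one}}

We use Theorem~\ref{thm:two}, which is proved independently in the next section. By the case $t=1$, it is enough to count the pairs with $t(X,Y)=0$. For such a pair, $\alpha X+\beta Y$ is a scalar matrix for some real $(\alpha,\beta)\ne(0,0)$. In terms of the points
$$
z_{ij}=(x_{ij},y_{ij})\in A\times A,
$$
this says that the $z_{ij}$ with $i\ne j$ lie on a line through the origin, and that the $z_{ii}$ lie on a parallel line. Every line contains at most $|A|$ points of $A\times A$.

Suppose first that the points $z_{ii}$ are not all equal. Then they determine both lines. Dividing the lines dyadically according to how many points of $A\times A$ they contain and applying Lemma~\ref{lem:ST}, we find that the number of such pairs is
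$$
\ll|A|^{n^2-n}\sum_{2\le2^j\le|A|}\frac{|A|^4}{2^{3j}}\,2^{jn}\ll|A|^{n^2+1}.
$$

Suppose next that the points $z_{ii}$ are all equal. There are $|A|^2$ choices for their common value, and $A\times A$ is covered by at most $|A|^2$ lines through the origin. So this case contributes at most $|A|^{n^2-n+4}$ pairs, which is smaller than the bound claimed.

\section{Proof of Theorem~\ref{thm:two}}

It suffices to prove the bound for the commuting pairs with $t(X,Y)=t$, and then to sum over the larger values of $t$. Put
$$
k=\lfloor n/37\rfloor,\qquad\rho=\lceil t/2000\rceil.
$$
Since $n\ge10^7$ and $t\le n$, we have
$$
k\ge n/38\qquad\text{and}\qquad28\rho\le k.
$$
We distinguish three cases.

Suppose first that $\sigma(X)<k$ and $\sigma(Y)<k$. By Lemma~\ref{lem:sigma} these pairs lie in a set of dimension at most $8kn\le n^2/4$. By Corollary~\ref{cor:count} there are $O(|A|^{n^2/4})$ of them, which is acceptable.

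Suppose next that some $W=\alpha X+\beta Y$ with $(\alpha,\beta)\ne(0,0)$ satisfies
$$
\sigma(W)\le\rho-1<t/2000.
$$
After scaling, either $W=X$ or $W=Y+\lambda X$ with $\lambda\in\C$. So $(X,Y)$ is determined by $W$, by one matrix in the centraliser of $W$ and by at most one further parameter. Fix the value $\tau=\tau(W)$, which is at least $t$. If $\tau\ge2$, then Lemmas~\ref{lem:dim} and~\ref{lem:sigma} place $(X,Y)$ in a constructible set of dimension at most
$$
1+\left(\frac t{500}+1\right)n+n(n-\tau)\le n^2-\frac{\tau n}4\le n^2-\frac{tn}4.
$$
If $\tau=1$, then $t=\rho=1$ and $W$ is a diagonal matrix with $n-1$ equal diagonal entries. Such matrices form a set of dimension $2$, so $(X,Y)$ lies in a constructible set of dimension at most
$$
3+n(n-1)\le n^2-\frac{tn}4.
$$
By Corollary~\ref{cor:count}, this case contributes $O(|A|^{n^2-tn/4})$ pairs.

Finally, suppose that neither of the previous cases holds. By Lemma~\ref{lem:good}, the pair $(X,Y)$ is $(I,\rho)$-good for one of the $O(1)$ sets $I$ of size $k$. It also belongs to the set $\cZ_t$ of Lemma~\ref{lem:dim}, which is constructible and invariant under simultaneous conjugation. By Corollary~\ref{cor:main}, the number of these pairs is
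$$
\ll|A|^{n^2+t+2-\rho k/16}.
$$
For $n\ge10^7$ we have
$$
\frac{\rho k}{16}-t-2\ge\frac{tn}{2000\cdot38\cdot16}-3t\ge10^{-7}tn,
$$
and the theorem follows.

\section{Proof of Theorem~\ref{thm:three}}

Every pair with $t(X,Y)=0$ commutes, and by Theorem~\ref{thm:two} the other commuting pairs number $O(T^{n^2})$. So we need only count the pairs for which the points $z_{ij}=(x_{ij},y_{ij})$ with $i\ne j$ lie on a line through the origin and the points $z_{ii}$ lie on a parallel line.

Unless $X$ and $Y$ are both scalar, the direction of these lines is unique. It is then given by a primitive vector $(a,b)\in\Z^2$, determined up to sign, with $|a|,|b|\le2T$. There are $O(T^2)$ such directions and $O(T^2)$ pairs of scalar matrices. We may therefore count each direction separately, at the cost of an error $O(T^4)$.

Fix a direction and put
$$
h=\max\{|a|,|b|\},\qquad g=\min\{|a|,|b|\}.
$$
For $u\in\Z$, let $r(u)$ be the number of points of $A_T\times A_T$ on the line $bx-ay=u$. The number of pairs $(X,Y)$ with this direction is
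\begin{equation}
\label{eq:direction}
r(0)^{n^2-n}\sum_{u\in\Z}r(u)^n.
\end{equation}
We have $r(u)=0$ for $|u|>T(h+g)$. In the remaining range, consecutive integer points on the line differ by $(a,b)$, so $r(u)=\psi(u)+O(1)$. Here $\psi(u)=2T/h$ for $|u|\le T(h-g)$ and, if $g>0$, the function $\psi$ decreases linearly to zero as $|u|$ goes from $T(h-g)$ to $T(h+g)$. Since $h\le2T$, comparing the sum with an integral gives
$$
\sum_{u\in\Z}r(u)^n=2T\left(h-g+\frac{2g}{n+1}\right)\left(\frac{2T}h\right)^n+O\bigl(T^nh^{2-n}\bigr).
$$
Hence~\eqref{eq:direction} is equal to
\begin{equation}
\label{eq:onedirection}
\left(h-g+\frac{2g}{n+1}\right)\frac{(2T)^{n^2+1}}{h^{n^2}}+O\bigl(T^{n^2}h^{2-n^2}\bigr).
\end{equation}

For $h\ge2$ there are four directions for each $1\le g<h$ coprime to $h$. For $h=1$ there are two directions with $g=0$ and two with $g=1$. Thus for every $h$ there are $4\varphi(h)$ directions, and the average value of $g$ over them is $h/2$. Summing~\eqref{eq:onedirection}, we obtain
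$$
C_n(A_T)=\left(2+\frac4{n+1}\right)(2T)^{n^2+1}\sum_{h\le2T}\frac{\varphi(h)}{h^{n^2-1}}+O\bigl(T^{n^2}\bigr).
$$
Extending the sum to all $h\ge1$ changes the right hand side by $O(T^4)$. The result now follows from the identity
$$
\sum_{h\ge1}\frac{\varphi(h)}{h^{n^2-1}}=\frac{\zeta(n^2-2)}{\zeta(n^2-1)}.
$$

\end{document}
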